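\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand{\co}{\colon\thinspace}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\thin}{M_{\mathrm{thin}}}
\newcommand{\bad}{\Omega_{\mathrm{bad}}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Length}{Length}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Div}{div}

\begin{document}

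\title[Sharp growth at large radii]{Sharp growth in the universal cover\\ at large radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq 3$, and let $g$ be a second metric on $M$ with smaller total volume. Must the universal cover of $(M,g)$ contain an $r$-ball larger than the hyperbolic $r$-ball? Guth conjectured that it must, for every $r$. We prove this for all $r\geq R_n$, where $R_n$ depends only on the dimension, and we characterize the case of equality. Earlier results in these dimensions either let the radius depend on $g$ or require the volume of $g$ to be small.
\end{abstract}

\maketitle

\section{Introduction}

For a Riemannian manifold $X$ and a radius $r>0$, we write $V_r(X)$ for the supremum of the volumes of the $r$-balls in $X$. When a closed manifold $M$ carries a metric $g$, we write $\Mt$ for its universal cover with the lifted metric. This paper proves the following comparison with hyperbolic space $\Hn$.

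\begin{theorem}[Main theorem]\label{thm:main}
For every $n\geq 3$ there is a radius $R_n\geq 1$ with the following property. Let $(M,\mathrm{hyp})$ be a closed, connected hyperbolic $n$-manifold, and let $g$ be a Riemannian metric on $M$ with $\Vol(M,g)\leq\Vol(M,\mathrm{hyp})$. Then for all $r\geq R_n$ we have
\[V_r(\Mt)\geq V_r(\Hn).\]
If equality holds for one such $r$, then $\Vol(M,g)=\Vol(M,\mathrm{hyp})$ and $g$ has constant curvature $-1$.
\end{theorem}

Multiples of the hyperbolic metric show that neither inequality can be improved. The theorem establishes the following conjecture of Guth for all $r\geq R_n$. It does not settle the radii $r<R_n$.

\begin{conjecture}[Conjecture 2 of~\cite{guth11}]\label{conj:guth}
If $(M,\mathrm{hyp})$ is a closed hyperbolic $n$-manifold and $\Vol(M,g)<\Vol(M,\mathrm{hyp})$, then $V_r(\Mt)>V_r(\Hn)$ for all $r>0$.
\end{conjecture}

Chodosh and Vikman~\cite{chodosh26} recently proved the case $n=2$ using uniformization, and Karam and Sabourau~\cite{karam26} proved an analogue for graphs. For $n\geq3$ there have been two kinds of partial results. The first is the entropy theorem of Besson, Courtois, and Gallot~\cite{besson95}. It has the sharp hypothesis, but it gives the conclusion only beyond a radius that depends on $M$ and $g$. The second kind has a uniform range of radii but a much stronger hypothesis. The best result of this kind is due to Zhang.

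\begin{theorem}[\cite{zhang26}]\label{thm:zhang}
For each $n\geq2$ there is $\delta_n>0$ such that, on a closed, oriented, connected hyperbolic $n$-manifold, every metric $g$ with $\Vol(M,g)<\delta_n\Vol(M,\mathrm{hyp})$ satisfies $V_r(\Mt)\geq V_r(\Hn)$ for all $r\geq1$.
\end{theorem}

Before that, Guth~\cite{guth11} had treated $r=1$ and Karam~\cite{karam15} had treated $n=2$. Sabourau~\cite{sabourau22} had obtained the conclusion when $\Vol(M,g)<\delta_n$, and Alpert~\cite{alpert24} when $(\Vol(M,g))^2<\delta_n\Vol(M,\mathrm{hyp})$.

For $n\geq3$, Theorem~\ref{thm:main} contains both kinds of results. In the first part of the next statement, letting $r\to\infty$ gives the entropy inequality for metrics on $M$, and taking $\lambda=R_n$ gives Theorem~\ref{thm:zhang}, because $V_r(\Hn)/r^n$ increases with $r$.

\begin{corollary}\label{cor:scaling}
Let $(M,\mathrm{hyp})$ be as in Theorem~\ref{thm:main}.
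\begin{enumerate}
\item If $\lambda>0$ and $\Vol(M,g)\leq\lambda^{-n}\Vol(M,\mathrm{hyp})$, then $V_r(\Mt)\geq\lambda^{-n}V_{\lambda r}(\Hn)$ for all $r\geq R_n/\lambda$.
\item If $\Vol(M,g)\leq\Vol(M,\mathrm{hyp})$, then $V_r(\Mt)\geq c_nV_r(\Hn)$ for all $r>0$, where $c_n>0$ depends only on $n$.
\end{enumerate}
\end{corollary}

Section~\ref{sec:overview} outlines the argument and identifies the ideas it borrows. Section~\ref{sec:bary} collects facts about barycenters, and Section~\ref{sec:thin} shows how to discard the region where unit balls are small. Section~\ref{sec:map} constructs a map from $(M,g)$ to $(M,\mathrm{hyp})$, and Section~\ref{sec:geodesics} uses it to estimate distances. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:open} describes what remains open.

\section{Relationship with earlier proofs}\label{sec:overview}

The method of~\cite{besson95} sends $x\in\Mt$ to the barycenter in $\Hn$ of a measure that decays exponentially with the distance from $x$. At decay rate $n-1$, the Jacobian of this map would be at most $1$. We use measures on $\Hn$ rather than on its boundary, as in~\cite{sambusetti99}. We also use the fact that a Jacobian close to $1$ forces a nearly isometric differential, as in~\cite{besson95,song25}.

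Since only balls of radius $r$ are controlled, we truncate the measure at distance $r$, as in Gromov's smoothing technique~\cite{gromov82,balacheff19}. Roughly, if $m(x)$ is the total mass, the truncation changes the Jacobian bound to
\[1+\frac{(\text{outer term})-(\text{inner term})}{m(x)}+(\text{quadratic error}).\]
The outer term is a multiple of $\Vol B(x,r)$, the inner term comes from points near $x$, and in $\Hn$ they cancel exactly. The proof has three further parts.
\begin{enumerate}
\item The bound is useless where $m$ is small. Near large unit balls we raise $m$ by adding an auxiliary measure. We discard the rest of $M$ by Lemma~\ref{lem:thin}, a relative version of Papasoglu's method of minimal separating sets~\cite{papasoglu20}; compare~\cite{nabutovsky22,alpert22,zhang26}.
\item We let $\delta$ measure the total failure of our map to be an isometry. Preimages of hyperbolic geodesics give upper bounds on distances in $\Mt$, and so they control the inner term and the quadratic error in terms of $\delta$. Averaging over geodesics in this way is in the spirit of~\cite{katok82,cheeger96,chodosh26}.
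\item We show that after integration over $M$, all the errors are a small fraction of the total defect in the Jacobian bound, provided that $r$ is large. The defect is then at most a small fraction of itself, so it vanishes. This step is what removes all loss from the constants.
\end{enumerate}

We now fix notation for Sections~\ref{sec:bary}--\ref{sec:main}. We write $M=(M,g)$ and $M_0=(M,\mathrm{hyp})$, with distances $d$ and $d_0$ on them and on their universal covers. Let $\iota\co\Mt\to\Hn$ be a lift of the identity. Equivariance always refers to $\pi_1(M)$, and we identify invariant objects with their quotients. Set
\[h=n-1,\qquad v_t=V_t(\Hn),\qquad\theta=e^{-hr}.\]
We assume that
\begin{equation}\label{eq:standing}
\Vol M\leq\Vol M_0\qquad\text{and}\qquad V_r(\Mt)\leq v_r
\end{equation}
for one radius $r$ that is sufficiently large in terms of $n$. Our goal is to show that $M$ is isometric to $M_0$. Because $\pi_1(M)$ is residually finite, we may pass to a finite cover and assume that $M$ is oriented and that its noncontractible loops have length greater than $6r$.

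The positive constants $c$ and $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $n$. For example, $\theta v_r\lesssim1$. We write $o(A)$ for a quantity whose absolute value is at most $A$ times a function of $n$ and $r$ \emph{alone} that tends to $0$ as $r\to\infty$. Matrix norms are Hilbert--Schmidt norms, and $u\otimes w$ is the map $\langle w,\cdot\rangle u$. Finally, $\Length$ and $\Area$ denote the Hausdorff measures of dimensions $1$ and $n-1$.

\section{Barycenters}\label{sec:bary}

The assumption $n\geq3$ is needed for the following algebraic inequality.

\begin{theorem}[Proposition B.5 of~\cite{besson95}]\label{thm:bcg}
Every positive definite symmetric $n\times n$ matrix $A$ of trace $1$ satisfies
\[\frac{(\det A)^{1/2}}{\det(I-A)}\leq\frac{n^{n/2}}{h^n}\left(1-c\abs{A-\tfrac1nI}^2\right).\]
\end{theorem}

We use it in the following form.

\begin{lemma}\label{lem:algebra}
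Let $u$ and $w$ be maps from a probability space with measure $\pi$ to two oriented Euclidean $n$-spaces, with $\abs u=1$ and $\int\abs w^2d\pi\leq1$. Let $Z\geq0$ be symmetric, suppose that $H=I-\int u\otimes u\,d\pi+Z$ is invertible, and set
\[\Lambda=hH^{-1}\int u\otimes w\,d\pi.\]
\begin{enumerate}
\item We have $\abs{\det\Lambda}\leq1-c\min\bigl(1,\abs{H-\frac hnI}^2\bigr)$.
\item If $H\geq\frac1{10}I$, then some orientation-preserving isometry $U$ satisfies
\[\abs{\Lambda-U}^2+\int\abs{Uw-u}^2d\pi\lesssim1-\det\Lambda.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\int u\otimes u\,d\pi$ and $A'=\int u\otimes w\,d\pi$. The Cauchy--Schwarz inequality for Gram determinants gives
\[(\det A')^2\leq\det A\cdot\det\int w\otimes w\,d\pi\leq n^{-n}\det A.\]
So for (1) we may assume $A>0$. Then $0<I-A\leq I$, which implies $\det H\geq(1+\tr Z)\det(I-A)$. Theorem~\ref{thm:bcg} now gives
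\[\abs{\det\Lambda}\leq\frac{1-c\abs{A-\frac1nI}^2}{1+\tr Z},\]
and (1) follows.

For (2), let $\gamma=1-\det\Lambda$. Since $\abs\Lambda\lesssim1$, we may assume that $\gamma$ is small. Then $\abs{A-\frac1nI}^2+\tr Z\lesssim\gamma$. Thus $H-\frac hnI$ has norm $O(\sqrt\gamma)$ and trace $O(\gamma)$, so $\det H=(h/n)^n(1+O(\gamma))$ and $\det(nA')=1+O(\gamma)$. Choose $U$ so that $A'U^{-1}$ is symmetric and positive definite. By the inequality of arithmetic and geometric means,
\[\int\langle u,Uw\rangle\,d\pi=\tr(A'U^{-1})\geq1-C\gamma.\]
Hence $\int\abs{Uw-u}^2d\pi\lesssim\gamma$. It follows that $A'U^{-1}=A+O(\sqrt\gamma)$, and so $\Lambda=U+O(\sqrt\gamma)$.
\end{proof}

Fix a smooth convex function $G$ on $[0,\infty)$ with $G(0)=0$ and $\tanh s\leq G'(s)\leq1$, such that $G'(s)=\tanh s$ near $0$ and $G'(s)=1$ for $s\geq1$. Given $z,p\in\Hn$, let $s=d_0(z,p)$, and let $u$ be the unit vector at $z$ pointing toward $p$ (any fixed unit vector if $p=z$). As a function of $z$, the quantity $G(s)$ is smooth, with gradient $-G'u$ and Hessian $I-u\otimes u+P$, where
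\[P=G''u\otimes u+(G'\coth s-1)(I-u\otimes u).\]
We have $P\geq0$ and $\abs P\lesssim e^{-2s}$. The Hessian and its covariant derivative are $O(1)$.

Let $(Y,dy)$ be a measure space with a measurable map $p\co Y\to\Hn$, and let $x$ range over a Riemannian manifold. A \textbf{\textit{family of weights}} is a measurable function $a(x,y)\geq0$ with three properties.
\begin{itemize}
\item Locally in $x$, it is bounded, is uniformly Lipschitz in $x$, and vanishes for $y$ outside a set of finite measure whose image under $p$ is bounded.
\item For each $x$ and almost every $y$, the function $a(\cdot,y)$ is $C^1$ near $x$.
\item For each $x$, the measure $p_*(a(x,y)\,dy)$ is not supported on a geodesic.
\end{itemize}
Its \textbf{\textit{mass}} is $m(x)=\int a\,dy$, and its \textbf{\textit{energy}} is $\mathcal E(x)=\frac1m\int_{a>0}\abs{\nabla a}^2/a\,dy$, where the gradient is in $x$.

The \textbf{\textit{potential}} $z\mapsto\int a(x,y)G(d_0(z,p(y)))\,dy$ is proper and has positive definite Hessian. Its minimum point $F(x)$ defines the \textbf{\textit{barycenter map}}. By dominated convergence and the implicit function theorem, $F$ is $C^1$, and at $z=F(x)$ we have
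\begin{equation}\label{eq:bary}
\int aG'u\,dy=0,\qquad\bH\,dF=\int G'u\otimes\nabla a\,dy,
\end{equation}
where $\bH=\int a(I-u\otimes u+P)\,dy$ is the Hessian of the potential.

Suppose that $\mathcal E$ is finite. On any tangent $n$-plane we can apply Lemma~\ref{lem:algebra} with $d\pi=a\,dy/m$, with $Z=\int P\,d\pi$, and with $w$ the projection of $G'\nabla a/(a\sqrt{\mathcal E})$. It shows that the Jacobian of $F$ on that plane has absolute value at most
\begin{equation}\label{eq:jac-energy}
\bigl(\sqrt{\mathcal E}/h\bigr)^n\left(1-c\min\left(1,\abs{\tfrac1m\bH-\tfrac hnI}^2\right)\right).
\end{equation}

\section{Discarding the thin part}\label{sec:thin}

The \textbf{\textit{thin part}} $\thin$ is the open set of $x\in M$ with $\Vol B(x,1)<1/(2^{n+1}n!)$. Let $\rho(x)\in[0,\infty]$ be the distance from $x$ to $M\setminus\thin$. From now on, $Y=Y_1\sqcup Y_2$ consists of two copies of $\Mt$ with the Riemannian measure.

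\begin{lemma}\label{lem:thin}
Let $p\co Y\to\Hn$ be continuous and equivariant. Let $a$ be an invariant family of weights on $\Mt\times Y$ that vanishes when $d(x,y)\geq r$, and let $F\co M\to M_0$ be its barycenter map. Suppose that $D>n$ and that $\mathcal E\leq n^2$ on $\{\rho<3D\}$. Then there is $\rho_0\in(D,2D)$ such that $X=\{\rho\leq\rho_0\}$ satisfies
\[\Area\partial X+\abs{\int_{M\setminus X}F^*\omega}\lesssim\frac{\Vol\thin}D\]
for every smooth $n$-form $\omega$ on $M_0$ with $\abs\omega\leq1$.
\end{lemma}

The proof uses slicing of integral currents~\cite[4.2.1 and 4.3.8]{federer69}. If $T$ is integral and $\varphi$ is Lipschitz, then for almost every $t$ the restriction $T\res\{\varphi>t\}$ is integral. Its boundary differs from $(\partial T)\res\{\varphi>t\}$ by a current called the slice. The integral over $t$ of the mass of the slice is at most $\int\lip\varphi\,d\norm T$, where $\lip\varphi$ is the pointwise Lipschitz constant and $\norm T$ is the mass measure.

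\begin{proof}
We may assume that $\thin$ is nonempty. Fix a small $\epsilon>0$.

\emph{Step 1: a hierarchy of cycles.} We construct integral $(n-k)$-cycles $T_I$, indexed by sequences $I$ of length $k=0,\ldots,n$, starting from $T_\emptyset=[M]$. Given those with $\abs I=k<n$, consider the finite Borel partitions $\{C_i\}$ of $M$ into sets of diameter at most $2r$ such that every $T_I\res C_i$ is integral. These exist by slicing. Choose one for which the total mass of the cycles
\[T_{Ii}=\partial(T_I\res C_i)\]
is within $\epsilon$ of the infimum. One partition serves for all $I$ of length $k$, and $\sum_iT_{Ii}=\partial T_I=0$. Therefore summing the cycles over any one entry of their index gives zero.

Let $\mu_k=\sum_{\abs I=k}\norm{T_I}$. For each Lipschitz $\varphi\geq0$ whose support has diameter at most $2r$, we claim that
\begin{equation}\label{eq:replace}
\int\varphi\,d\mu_{k+1}\leq2\int\lip\varphi\,d\mu_k+\epsilon\sup\varphi.
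\end{equation}
Indeed, compare the chosen partition with the one consisting of $\{\varphi>t\}$ and the sets $C_i\setminus\{\varphi>t\}$. For almost every $t>0$, this shows that $\mu_{k+1}\{\varphi>t\}$ is at most $\epsilon$ plus the masses of the slices of all $T_I$ and all $T_I\res C_i$. Integrating over $t$ gives~\eqref{eq:replace}.

\emph{Step 2: the support of $\mu_n$ avoids $\thin$.} A point $x$ of this support has $\mu_n\{x\}\geq1$. Applying~\eqref{eq:replace} successively to $(1-d(x,\cdot))_+^k/k!$ for $k=n,\ldots,1$ gives $1/n!\leq2^n(\Vol B(x,1)+\epsilon)$. For small $\epsilon$, this implies $x\notin\thin$.

\emph{Step 3: choice of $\rho_0$.} The functions $a(\cdot,y)/m$ descend to Lipschitz functions $\varphi_y$ on $M$, indexed by $y\in Y/\pi_1(M)$, whose supports have diameter at most $2r$. They satisfy $\int\varphi_y\,dy=1$, and at every point of $\{\rho<3D\}$ they satisfy $\int\lip\varphi_y\,dy\leq2\sqrt{\mathcal E}\leq2n$. Apply~\eqref{eq:replace} to $\varphi_y$ times a piecewise linear function of $\rho$, and integrate over $y$. For $t_1<t_2<3D-1$ we obtain
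\[\mu_{k+1}\{t_1\leq\rho\leq t_2\}\lesssim\mu_k\{t_1-1\leq\rho\leq t_2+1\}+\epsilon\int\sup\varphi_y\,dy.\]
The last integral is finite and independent of $\epsilon$. Since $\mu_0$ is the volume measure, for small $\epsilon$ induction gives $\sum_k\mu_k\{D\leq\rho\leq2D\}\lesssim\Vol\thin$. Using also the coarea inequality, we choose $\rho_0\in(D,2D)$ such that $\Area\{\rho=\rho_0\}$ and the derivative of $t\mapsto\sum_k\mu_k\{\rho\leq t\}$ at $\rho_0$ are both $O(\Vol\thin/D)$.

\emph{Step 4: Stokes' theorem.} Choose a base point in each piece of each partition. A sequence $I$ of length $k$ determines base points $x_1,\ldots,x_k$, and $T_I$ is supported in $\bigcap_lB(x_l,3r)$. Given a point of this intersection and a lift $x\in\Mt$ of it, each $x_l$ has a unique lift $\tilde x_l$ in $B(x,3r)$. Let $\nu_l$ be the uniform probability measure on the unit ball around $\iota(\tilde x_l)$. For $(t_0,\ldots,t_k)$ in the spherical simplex $\{t_l\geq0,\ \sum t_l^2=1\}$, take the barycenter of
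\[t_0^2\,p_*\Bigl(\frac{a(x,y)}{m(x)}\,dy\Bigr)+t_1^2\nu_1+\cdots+t_k^2\nu_k.\]
This defines a $C^1$ map to $M_0$. Pull back $\omega$ and integrate over the simplex, to obtain an $(n-k)$-form $\alpha_I$ on $\bigcap_lB(x_l,3r)$. In particular, $\alpha_\emptyset=F^*\omega$.

Over $\{\rho<3D\}$ the enlarged family of weights has energy at most $n^2+4k$, so $\abs{\alpha_I}\lesssim1$ there, by~\eqref{eq:jac-energy}. Since $\omega$ is closed, $d\alpha_I$ is a signed sum of the $k$ forms obtained by omitting one of the base points. The face $t_0=0$ contributes nothing, because on it the map is locally independent of $x$, and $k\leq n$. By smooth approximation of the $C^1$ maps, we may use this formula in Stokes' theorem for integral currents.

For small $t>0$, let $\chi\co M\to[0,1]$ be smooth, equal to $0$ near $X$ and to $1$ on $\{\rho\geq\rho_0+t\}$, with $\abs{d\chi}\leq2/t$. Set $\mathcal S_k=\sum_{\abs I=k}T_I(\chi\alpha_I)$. Then $\mathcal S_0=\int_M\chi F^*\omega$, and $\mathcal S_n=0$ by Step~2. Also,
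\[\mathcal S_{k+1}=\sum_{I,i}(T_I\res C_i)(d\chi\wedge\alpha_{Ii}+\chi\,d\alpha_{Ii})=\sum_{I,i}(T_I\res C_i)(d\chi\wedge\alpha_{Ii})\pm\mathcal S_k,\]
because a term of $d\alpha_{Ii}$ that omits an entry of $I$ cancels when we sum over that entry. Therefore
\[\abs{\mathcal S_0}\lesssim\frac1t\sum_k\mu_k\{\rho_0<\rho\leq\rho_0+t\}.\]
Letting $t\to0$ finishes the proof.
\end{proof}

\section{The comparison map}\label{sec:map}

We now choose the weights. Fix $\zeta\in(0,1)$, which will tend to $0$ at the very end, and set
\[K=r^{1/20},\qquad D=\frac{\log K}{4n},\qquad h'=h+r^{-1/2}.\]
Fix a smooth nondecreasing function $\kappa$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
\[f(t)=\int_t^\infty\kappa'(t')e^{-ht'}dt',\qquad k(t)=\kappa(t)e^{-ht}+f(t),\qquad\psi=(k-\theta)_+.\]
Then $f$ is nonincreasing and supported in $[0,2]$. Also $k'=-h\kappa e^{-ht}$ and $k\geq e^{-2h}e^{-ht}$. Let
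\[m_*(x)=\int_{B(x,r)}e^{-hd(x,y)}dy,\qquad S=\{m_*\leq K^2\}\subseteq M.\]
For $y\in Y$, define
\[k_y(t)=\begin{cases}k(t)&\text{if }y\in Y_1,\\ (K^2\mathbf 1_S(y)+\zeta)e^{-h't}&\text{if }y\in Y_2.\end{cases}\]
Writing $t=d(x,y)$, our family of weights is
\[a(x,y)=(k_y(t)-k_y(r))_+.\]
On $Y_1$ it equals $\psi(t)$. The copy $Y_2$ is the auxiliary measure mentioned in Section~\ref{sec:overview}. From now on, $m$ is the mass of this family.

Let $e$ be the unit vector at $x$ pointing toward $y$, and let $b=-\frac1hk_y'(t)\mathbf 1_{t<r}$, so that $\nabla a=hbe$. By~\eqref{eq:standing} and the inequality $\abs{k_y'}\leq h'k_y$, we have
\begin{equation}\label{eq:tail}
\int_{t<r}k_y(r)\,dy\lesssim1,\qquad\int b\,dy\lesssim m+1.
\end{equation}
The error caused by the auxiliary measure will be
\begin{equation}\label{eq:E}
E(x)=\int_{Y_2}(b-a)\,dy=\int_{B(x,r)}(K^2\mathbf 1_S+\zeta)\Bigl(\frac{e^{-h't}}{h\sqrt r}+e^{-h'r}\Bigr)dy.
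\end{equation}
It satisfies $0\leq E\leq o(m+1)$.

We will need the points of $Y_1$ to be placed in $\Hn$ by the barycenter map itself. This can be arranged by minimizing a nonlocal functional, as Jost does in~\cite{jost94}.

\begin{lemma}\label{lem:fixed}
There is an equivariant $C^1$ map $F\co\Mt\to\Hn$ that is the barycenter map of $a$ when $p=F$ on $Y_1$ and $p=\iota$ on $Y_2$.
\end{lemma}

\begin{proof}
In this proof only, bounds may depend on all the data. Let $\Phi_x$ be the part of the potential that comes from $Y_2$. Since $\zeta>0$, it has positive definite Hessian, and it grows linearly in $d_0(\cdot,\iota(x))$, uniformly in $x$. For continuous equivariant maps $F_1,F_2$, define
\begin{align*}
\mathcal F(F_1,F_2)={}&\int_M\int_{\Mt}\psi(d(x,y))\,G\bigl(d_0(F_1(x),F_2(y))\bigr)\,dy\,dx\\
&+\int_M\bigl(\Phi_x(F_1(x))+\Phi_x(F_2(x))\bigr)\,dx.
\end{align*}
This functional is symmetric, and it is convex along geodesic homotopies. For fixed $F_2$ it is minimized by the barycenter map $\mathcal BF_2$ obtained from $p=F_2$ on $Y_1$.

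A bound on $\mathcal F(F_1,F_2)$ bounds $\int_Md_0(F_2,\iota)$. This bounds the value of the potential at $\iota(x)$, and hence bounds $d_0(\mathcal BF_2(x),\iota(x))$, uniformly in $x$. The Hessian of $\Phi_x$ at $\mathcal BF_2(x)$ is then bounded below, so~\eqref{eq:bary} bounds the Lipschitz constant of $\mathcal BF_2$.

In a minimizing sequence we may replace $(F_1,F_2)$ by $(\mathcal BF_2,\mathcal B\mathcal BF_2)$. The Arzel\`a--Ascoli theorem then gives a minimizing pair. If $F$ is the pointwise midpoint of this pair, then $(F,F)$ is also minimizing, by symmetry and convexity. Thus $F=\mathcal BF$.
\end{proof}

We fix this map $F$, with its Hessian $\bH$ from~\eqref{eq:bary}, and let $J=\det dF$. For a compact set $\Omega\subseteq M$ and almost every $z\in M_0$, let $\deg_\Omega(z)$ be the number of preimages of $z$ in $\Omega$, counted with the sign of $J$.

\begin{lemma}\label{lem:omega}
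There is a compact set $\Omega\subseteq M$ on which $m\geq K$, $\bH\geq\frac m8I$, and $\abs{dF}\lesssim1$, such that
\begin{align}
\Area\partial\Omega&\lesssim\Vol(M\setminus\Omega)+\Vol\bad+o(\Vol\thin),\label{eq:perimeter}\\
\int_{M_0}\abs{1-\deg_\Omega}&\leq(1-c)\Vol(M\setminus\Omega)+o(\Vol\bad+\Vol\thin).\label{eq:degree}
\end{align}
Here $\bad$ is the subset of $\Omega$ where $\bH$ has an eigenvalue at most $\frac35m$.
\end{lemma}

\begin{proof}
First we show that $m\geq K$ on $\{\rho<3D\}$. Integrating the inequality $\psi\geq k-\theta$ over $B(x',r)$ gives
\begin{equation}\label{eq:mass}
m(x)\geq c\,e^{-hd(x,x')}m_*(x')-C
\end{equation}
for all $x,x'$. Suppose that $x$ is within $3D$ of a point $x_0\notin\thin$. If $B(x_0,1)$ contains a point outside $S$, then~\eqref{eq:mass} gives $m(x)\gtrsim K^2e^{-3nD}=K^{5/4}$. Otherwise, the copy of $B(x_0,1)$ in $Y_2$ gives the same bound.

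The family $a$ may have infinite energy, so we compare it with
\[a^\flat=\Bigl(\sqrt{k_y(t)}-\sqrt{k_y(r)}\Bigr)_+^2,\]
using the same map $p$. We mark the associated objects by $\flat$. We have $0\leq a-a^\flat\leq2\sqrt{k_y(r)a}$ and $\abs{\nabla a^\flat}^2/a^\flat\leq h'^2k_y(t)\mathbf 1_{t<r}$. So~\eqref{eq:tail} implies that on $\{\rho<3D\}$,
\begin{equation}\label{eq:flat}
\int\abs{\frac am-\frac{a^\flat}{m^\flat}}dy=o(1),\qquad\mathcal E^\flat\leq h^2+o(1).
\end{equation}
Let $X$ be the set that Lemma~\ref{lem:thin} provides for $a^\flat$.

Let $\sigma$ be the least eigenvalue of $\bH^\flat/m^\flat$. On the open set $\{\rho<3D,\ \sigma>\frac14\}$, equation~\eqref{eq:bary} gives $\abs{dF^\flat}\lesssim1$, and therefore $\lip\sigma\lesssim1$. By the coarea inequality, there is $\sigma_0\in(\frac14,\frac12)$ with
\[\Area(X\cap\{\sigma=\sigma_0\})\lesssim\Vol(X\cap\{\sigma\leq\tfrac12\}).\]
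We set $\Omega=X\cap\{\sigma\geq\sigma_0\}$.

Let $x\in\Omega$, and divide each of the two potentials by its mass. By~\eqref{eq:flat}, their gradients and Hessians differ by $o(1)$ throughout $\Hn$. So the normalized potential of $a$ has gradient $o(1)$ at $F^\flat(x)$, and it has Hessian at least $\frac18I$ on a ball of radius $c$ around that point. It follows that $d_0(F(x),F^\flat(x))=o(1)$ and that the least eigenvalue of $\bH/m$ is $\sigma+o(1)$. In particular $\bH\geq\frac m8I$, and~\eqref{eq:bary} and~\eqref{eq:tail} give $\abs{dF}\lesssim1$. Also $\Omega\cap\{\sigma\leq\frac12\}\subseteq\bad$, which proves~\eqref{eq:perimeter}.

Now let $\omega$ be a smooth $n$-form on $M_0$ with $\abs\omega\leq1$. Since $F^\flat$ is homotopic to the identity,
\[\int_{M_0}(1-\deg_\Omega)\,\omega=\int_{M\setminus X}(F^\flat)^*\omega+\int_{X\setminus\Omega}(F^\flat)^*\omega+\int_\Omega\bigl((F^\flat)^*\omega-F^*\omega\bigr).\]
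The first term is $o(\Vol\thin)$, by Lemma~\ref{lem:thin}. On $X\setminus\Omega$ we have $\sigma<\frac12$, whereas $\frac hn\geq\frac23$. So by~\eqref{eq:jac-energy} and~\eqref{eq:flat}, the second term is at most $(1-c)\Vol(M\setminus\Omega)$. For the third term, we apply Stokes' theorem to the geodesic homotopy from $F$ to $F^\flat$ over $\Omega$, a set of perimeter at most $\Area\partial\Omega$~\cite[4.5.6 and 4.5.11]{federer69}. The tracks of the homotopy have length $o(1)$ and both differentials are $O(1)$, so this term is $o(\Area\partial\Omega)$. Using~\eqref{eq:perimeter} and taking the supremum over $\omega$ gives~\eqref{eq:degree}.
\end{proof}

\section{Lifting hyperbolic geodesics}\label{sec:geodesics}

Let $\varepsilon(x)$ be the distance from $dF_x$ to the set of orientation-preserving linear isometries. With $\zeta'=\zeta rv_r\Vol M$, we define the \textbf{\textit{defect}} to be
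\[\delta=\Vol(M\setminus\Omega)+\int_\Omega\varepsilon^2+\Area\partial\Omega+\int_{M_0}\abs{1-\deg_\Omega}+\zeta'.\]
The estimates in this section do not assume that $\delta$ is small.

Let $W$ be the set of interior points $x$ of $\Omega$ such that $\varepsilon(x)\leq\frac12$ and no other point of $\Omega$ has the same image in $M_0$. Let $W_0=F(W)$. We write $F^{-1}(z)$ for the preimage in $W$ of a point $z\in W_0$. We claim that
\begin{equation}\label{eq:W}
\Vol(M\setminus W)+\Vol(M_0\setminus W_0)\lesssim\delta.
\end{equation}
To see this, let $\Omega'=\partial\Omega\cup\{x\in\Omega:\varepsilon>\frac12\}$ and $N_0=F(\Omega')\cup\{\deg_\Omega\neq1\}$. Both have volume $O(\delta)$. Almost every point outside $N_0$ has only positive preimages in $\Omega$, hence exactly one, and this preimage lies in $W$. Finally, $J\geq2^{-n}$ on $\Omega\setminus\Omega'$, so
\[\Vol(\Omega\cap F^{-1}(N_0))\lesssim\Vol\Omega'+\int_{N_0}\abs{\deg_\Omega}\lesssim\delta.\]
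This proves~\eqref{eq:W}.

For a unit tangent vector $\xi$ of $M_0$ or $\Hn$, let $\xi_s$ be its image under the geodesic flow, which preserves the Liouville measure $d\xi$. We regard functions on $M_0$ as functions on the unit tangent bundle $T^1M_0$. Over $W_0$, evaluating $J$ and $dF$ at the preimage in $W$, we set
\[j=1/J,\qquad\lambda=1-J,\qquad q(\xi)=\abs{(dF)^{-1}\xi}\in[\tfrac23,2].\]
Write $dF=(I+\Xi)U$, where $U$ is an isometry and $\Xi$ is symmetric with $\abs\Xi=\varepsilon$. Let $Q$ be the traceless part of $-\Xi$, and write $Q(\xi)=\langle Q\xi,\xi\rangle$. Then over $W_0$,
\begin{equation}\label{eq:expand}
j-1=\lambda+O(\varepsilon^2),\qquad q(\xi)-1=Q(\xi)+\lambda/n+O(\varepsilon^2).
\end{equation}
Outside $W_0$ we set $j=\lambda=0$, $Q=0$, and $q=1$. The squared $L^2$ norms of $j-1$, $q-1$, and $Q$ are all $O(\delta)$.

Let $[\xi,s]\subseteq\Hn$ be the geodesic segment of length $s$ with initial vector $\xi$, and let $\widetilde\Omega,\widetilde W\subseteq\Mt$ be the preimages of $\Omega,W$. Set $\ell(\xi,s)=\infty$ if $[\xi,s]$ meets $F(\partial\widetilde\Omega)$. Otherwise set
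\[\ell(\xi,s)=\Length\bigl((\widetilde\Omega\setminus\widetilde W)\cap F^{-1}[\xi,s]\bigr).\]
The \textbf{\textit{delay}} of the segment is
\[\tau(\xi,s)=\tau_0(\xi,s)+\ell(\xi,s),\qquad\text{where }\tau_0(\xi,s)=\int_0^s(q(\xi_{s'})-1)\,ds'.\]

\begin{lemma}\label{lem:segments}
Suppose that $x,y\in\widetilde W$ map to the endpoints of $[\xi,s]$ and that $\ell(\xi,s)<\infty$. Then $x$ and $y$ are joined by an arc in $\widetilde\Omega\cap F^{-1}[\xi,s]$ of length at most $s+\tau(\xi,s)$. Moreover, for every $s>0$,
\begin{equation}\label{eq:crofton}
\int_{T^1M_0}\min(1,\ell(\xi,s))\,d\xi\lesssim(1+s)\delta.
\end{equation}
\end{lemma}

\begin{proof}
Since $F$ is proper, the set $\Sigma=\widetilde\Omega\cap F^{-1}[\xi,s]$ is compact. It lies in the interior of $\widetilde\Omega$, and its length is at most $\int_0^sq(\xi_{s'})\,ds'+\ell=s+\tau$.

Suppose that $x$ and $y$ lie in different components of $\Sigma$. Then some bounded open subset of $\widetilde\Omega$ contains $x$ but not $y$ and has boundary disjoint from $\Sigma$. The degree of $F$ on this open set is constant along $[\xi,s]$. But by the definition of $W$, it is $1$ at $F(x)$ and $0$ at $F(y)$. So $x$ and $y$ lie in one component. A compact connected set of finite length is arcwise connected~\cite[Lemma 3.12]{falconer86}, which proves the first assertion.

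Because $\min(1,\ell)$ is subadditive along geodesics, it suffices to prove~\eqref{eq:crofton} for $s=1$. Fix $z\in\Hn$, and consider the vectors $\xi$ based in $B(z,1)$. Their segments lie in $B'=B(z,2)$. In the Klein model centered at $z$, geodesics are straight lines, and over $B'$ the metric and the Liouville measure are comparable to the Euclidean ones.

Fix a Euclidean direction, and compose $F$ with the projection along that direction. The composition has differential $O(1)$ on $\widetilde\Omega\cap F^{-1}(B')$. So the lines in this direction that meet $F(\partial\widetilde\Omega)\cap B'$ have measure $O(\Area(\partial\widetilde\Omega\cap F^{-1}(B')))$. By the coarea formula, the lengths of the preimages of the lines in $(\widetilde\Omega\setminus\widetilde W)\cap F^{-1}(B')$ have integral at most $C$ times the volume of that set. Integrating over directions, and then over $z$ in a fundamental domain, gives the bound $C(\Area\partial\Omega+\Vol(\Omega\setminus W))\lesssim\delta$.
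\end{proof}

The contribution of $Q$ to the delay has some cancellation. The trivial bound in the next lemma would be $L^2$, which just fails to be enough in Section~\ref{sec:main}.

\begin{lemma}\label{lem:variance}
Let $Q$ be any traceless symmetric tensor field on $M_0$ with finite $L^2$ norm $\norm Q$. Then for $L\geq1$,
\[\int_{T^1M_0}\Bigl(\int_0^LQ(\xi_s)\,ds\Bigr)^2d\xi\lesssim L^{3/2}\norm Q^2.\]
\end{lemma}

\begin{proof}
We may assume that $Q$ is smooth and $L>2$. Let $\mathcal C(s)=\int Q(\xi_s)Q(\xi)\,d\xi$, so that the left side is $2L\int_0^L(1-s/L)\mathcal C(s)\,ds$. Let $\chi$ be the continuous function that vanishes outside $[1,L]$, is linear on $[1,2]$, and equals $1-s/L$ on $[2,L]$. Since $\abs{\mathcal C}\lesssim\norm Q^2$, it suffices to show that $\abs{\int\chi\,\mathcal C\,ds}\lesssim L^{1/2}\norm Q^2$.

For $z,p\in\Hn$, let $s$ and $u$ be as in Section~\ref{sec:bary}, and let $u'$ be the unit vector at $p$ pointing away from $z$. Set $\varphi(z,p)=\chi(s)(\sinh s)^{-h}Q(u')$, and define fields on $M_0$ by
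\[A_0=\int\varphi\,dp,\qquad A_1=\int\varphi u\,dp,\qquad A_2=\int\varphi\,(nu\otimes u-I)\,dp.\]
In polar coordinates, $n\int\chi\,\mathcal C\,ds=\int_{M_0}\langle A_2,Q\rangle$. So we need to prove $\norm{A_2}^2\lesssim L\norm Q^2$.

Differentiating in $z$, we have $\nabla s=-u$, $\nabla u=-(\coth s)(I-u\otimes u)$, and $\abs{\nabla u'}\lesssim1/\sinh s$. No derivative falls on $Q$, because $p$ is fixed. Thus
\[\nabla A_0=hA_1+E_1,\qquad\nabla A_1=A_2+E_2,\]
where $\abs{E_i}\lesssim\int(\abs{\chi'}+\chi e^{-s})(\sinh s)^{-h}\abs{Q_p}\,dp$. Averaging over spheres of a fixed radius does not increase $L^2$ norms, so $\norm{E_i}\lesssim\norm Q$ and $\norm{A_0}\lesssim L\norm Q$.

Since $A_2$ is traceless, $\Div A_1=\tr E_2$. Integration by parts gives
\[h\norm{A_1}^2=-\int A_0\tr E_2-\int\langle E_1,A_1\rangle,\]
so $\norm{A_1}^2\lesssim L\norm Q^2$. The Ricci curvature of $M_0$ is $-h$, so the Bochner formula says that
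\[\int\tr\bigl((\nabla A_1)^2\bigr)=\norm{\Div A_1}^2+h\norm{A_1}^2\lesssim L\norm Q^2.\]
Because $A_2$ is symmetric, the left side is at least $\frac12\norm{A_2}^2-C\norm{E_2}^2$.
\end{proof}

Next we compare balls. For $x\in\widetilde\Omega$ and $1\leq L\leq r$, consider the signed measure on $\Hn$ given by
\[\mathrm{vol}|_{B(F(x),L)}-F_*\bigl(\mathrm{vol}|_{B(x,L)}\bigr).\]
Let $\Theta_L(x)\in[0,1]$ be the mass of its positive part, divided by $v_L$. In particular, $\Vol B(x,L)\geq(1-\Theta_L(x))v_L$.

\begin{lemma}\label{lem:balls}
We have the following estimates.
\begin{enumerate}
\item For $1\leq L\leq r$, we have $\int_\Omega\Theta_L^2\lesssim\delta+\int_{T^1M_0}\min(1,\tau(\xi,L)^2)\,d\xi\lesssim L^2\delta$.
\item For $2\leq L\leq r$, we have $\Vol\{m_*\leq cL\}\lesssim\delta+\sup_{1\leq t\leq L}\int_\Omega\Theta_t^2$.
\item We have $\Vol\thin\lesssim\delta$ and $\int_ME=o(\delta)$.
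\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\widetilde W$, and let $\xi$ be based at $z=F(x)$. The function $s+\tau(\xi,s)$ increases at rate at least $\frac23$, so it is less than $L$ when $s<L-\frac32\tau(\xi,L)_+$. For such $s$, Lemma~\ref{lem:segments} shows that $F_*(\mathrm{vol}|_{B(x,L)})$ has density at least $j(\xi_s)$ at the far end of $[\xi,s]$. Since $(\sinh s)^h/v_L\lesssim e^{-(L-s)}$, we obtain
\[\Theta_L(x)\lesssim\int_{T^1_z}\Bigl(\min(1,\abs{\tau(\xi,L)})+\int_0^Le^{-(L-s)}\abs{j(\xi_s)-1}\,ds\Bigr)d\xi.\]
Squaring, integrating, and using~\eqref{eq:W} gives the first inequality in (1). The second follows from~\eqref{eq:crofton} and the bound $\int\tau_0(\xi,L)^2d\xi\lesssim L^2\delta$.

For (2), each $x\in\Omega$ satisfies
\[m_*(x)\geq h\int_0^re^{-ht}\Vol B(x,t)\,dt\gtrsim\int_1^L(1-\Theta_t(x))\,dt.\]
If $c$ is small and $m_*(x)\leq cL$, then the average of $\Theta_t(x)^2$ over $[1,L]$ is at least $\frac14$. This implies (2).

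For (3), on $\Omega\cap\thin$ we have $\Theta_1\geq\frac12$, so $\Vol\thin\lesssim\delta$. Taking $L=CK^2$ in (1) and (2) gives $\Vol S\lesssim K^4\delta$. Now integrate~\eqref{eq:E}, exchange the roles of $x$ and $y$, and use that $m_*\leq K^2$ on $S$. We get
\[\int_ME\lesssim K^2\bigl(K^2r^{-1/2}+e^{-\sqrt r}\bigr)\Vol S+\zeta v_r\Vol M\lesssim\bigl(K^8r^{-1/2}+r^{-1}\bigr)\delta.\]
This is $o(\delta)$, because $K^8=r^{2/5}$.
\end{proof}

Finally we estimate the inner term. If $x,y\in\widetilde W$ and $[\xi,s]$ runs from $F(x)$ to $F(y)$, set $\hat t=s+\max(\tau(\xi,s),-1)$. For all other pairs, set $\hat t=\infty$. Lemma~\ref{lem:segments} gives $\hat t\geq t=d(x,y)$, so
\begin{equation}\label{eq:hat}
0\leq f(\hat t)\leq f(t),\qquad0\leq\psi(\hat t)\leq\psi(t).
\end{equation}
With $u$, $G'$, and $P$ evaluated at the pair $(F(x),F(y))$, define
\[\bB(x)=\int_{\Mt}\bigl(f(\hat t)(I-u\otimes u)+\psi(\hat t)P\bigr)\,dy.\]
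Let $c_f=\int_{\Hn}f(d_0(z,p))\,dp$, which does not depend on $z$.

\begin{lemma}\label{lem:inner}
There is a function $\beta\geq0$ on $\Omega$ with $\beta\lesssim1$ and $\int_\Omega\beta^2\lesssim\delta$, such that
\begin{gather}
\abs{\bB-\tfrac hn\theta v_rI}+\abs{\int f(\hat t)\,dy-c_f}+\abs{\int f(\hat t)G'u\,dy}\lesssim\beta,\label{eq:inner1}\\
\tr\bB-h\theta v_r\geq\mathbf 1_W\cdot(\mathcal L\circ F)-C\beta^2.\label{eq:inner2}
\end{gather}
Here $\mathcal L$ is a function on $M_0$ of the form
\[\mathcal L(z)=\int_{T^1_z}\int_0^\infty\bigl(\alpha_1(s)(j(\xi_s)-1)+\alpha_2(s)(q(\xi_s)-1)\bigr)\,ds\,d\xi,\]
where $\alpha_1,\alpha_2$ depend only on $n$ and $r$ and satisfy $\abs{\alpha_i(s)}\lesssim e^{-2s}$.
\end{lemma}

\begin{proof}
On $\Omega\setminus W$ the integrals vanish, and we take $\beta=1$. For $x\in W$ we use polar coordinates at $z=F(x)$, in which $dy=j(\xi_s)(\sinh s)^hds\,d\xi$ on $\widetilde W$.

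We first evaluate the three integrals in~\eqref{eq:inner1} with $\hat t$ replaced by $s$ and $j$ replaced by $1$. The second becomes $c_f$. By symmetry, the third becomes $0$ and the first becomes a multiple of $I$. To find its trace, note that the Laplacian of $G(s)$ is $h+\tr P$ and that $G'=1$ wherever $\psi'\neq0$. Integration by parts on $\Hn$ therefore gives $\int\psi\,(h+\tr P)=-\int\psi'$. Since $-\psi'=h(\psi-f+\theta\mathbf 1_{s<r})$, the trace is
\[\int_{\Hn}(hf+\psi\tr P)=h\theta v_r.\]
This identity is the exact cancellation of the inner and outer terms.

Now set
\[\Upsilon(\xi,s)=(j(\xi_s)-1)^2+\tau_0(\xi,s)^2+\min(1,\ell(\xi,s)),\qquad\beta^2=\int_{T^1_z}\int_0^\infty e^{-2s}\Upsilon\,ds\,d\xi.\]
Then $\beta\lesssim1$, and $\int_\Omega\beta^2\lesssim\delta$ by~\eqref{eq:W} and~\eqref{eq:crofton}. Because $\hat t\geq s-1$, we have $\abs{\psi(\hat t)-\psi(s)}\lesssim e^{-hs}\sqrt\Upsilon$. We also have, for $s\neq r$,
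\[\psi(\hat t)\geq\psi(s)+\psi'(s)\tau_0-Ce^{-hs}\Upsilon.\]
Indeed, if $s>r$, or $\abs{\tau_0}\geq\frac12$, or $\ell\geq1$, then the right side is nonpositive for large $C$. Otherwise $\hat t=s+\tau_0+\ell$, and the inequality follows from $\psi\geq k-\theta$ and Taylor's theorem for $k$. Multiplying by $j=j(\xi_s)$, we get
\begin{gather*}
\abs{j\psi(\hat t)-\psi(s)}\lesssim e^{-hs}\sqrt\Upsilon,\\
j\psi(\hat t)-\psi(s)\geq\psi(s)(j-1)+\psi'(s)\tau_0-Ce^{-hs}\Upsilon.
\end{gather*}
The same estimates hold for $f$ with $e^{-(h+2)s}$ in place of $e^{-hs}$, because $f$ is smooth and supported in $[0,2]$.

Since $P\geq0$ and $\abs P\lesssim e^{-2s}$, integrating these estimates gives~\eqref{eq:inner1} and~\eqref{eq:inner2}, with
\[\alpha_1=(hf+\psi\tr P)\sinh^h,\qquad\alpha_2(s)=\int_s^\infty(hf'+\psi'\tr P)\sinh^h.\qedhere\]
\end{proof}

\section{Main proof}\label{sec:main}

We will show that the defect is controlled by the auxiliary parameter alone.

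\begin{theorem}\label{thm:defect}
Suppose that~\eqref{eq:standing} holds and that $r$ is sufficiently large in terms of $n$. Then for every $\zeta\in(0,1)$, the construction above satisfies
\[(\Vol M_0-\Vol M)+\delta\lesssim\zeta'.\]
\end{theorem}

We first deduce the results of the introduction from this statement.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R_n$ be the threshold in Theorem~\ref{thm:defect}, and suppose that~\eqref{eq:standing} holds for some $r\geq R_n$. Keep $r$ and $M$ fixed, and let $\zeta\to0$. We obtain $\Vol M=\Vol M_0$ and $\delta\to0$.

For each $\zeta$, push the volume measure of $W_0$ forward to $M_0\times M$ by $z\mapsto(z,F^{-1}(z))$. Take a weak limit of a subsequence. By~\eqref{eq:W} and the bound $\int_\Omega\varepsilon^2\leq\delta$, its marginals are the two volume measures. Lemmas~\ref{lem:segments} and~\ref{lem:balls} were based on the estimate $\int\min(1,\tau(\xi,s)^2)\,d\xi\lesssim(1+s)^2\delta$, which holds for all $s$ by~\eqref{eq:crofton}. Together with the distance bound in Lemma~\ref{lem:segments}, it gives, in polar coordinates,
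\[\int_{W_0}\int_{W_0}\min\Bigl(1,\bigl(d(F^{-1}(z),F^{-1}(z'))-d_0(z,z')\bigr)_+\Bigr)\,dz\,dz'\longrightarrow0.\]
So any two points $(z,x)$ and $(z',x')$ in the support of the limit satisfy $d(x,x')\leq d_0(z,z')$. The support is therefore the graph of a surjective $1$-Lipschitz map $M_0\to M$.

A surjective $1$-Lipschitz map between closed, connected Riemannian $n$-manifolds of equal volume is an isometry; see~\cite[Section 9]{burago10} or~\cite[Appendix C]{besson95}. Thus $g$ has constant curvature $-1$, and $V_r(\Mt)=v_r$. These conclusions, and the equality of volumes, pass from the finite cover to the original manifold.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:scaling}]
For (1), apply Theorem~\ref{thm:main} to $\lambda^2g$. For (2), only $r<R_n$ remains. By~\cite[Theorem 1]{alpert22}, a closed, oriented, connected manifold with nonzero simplicial volume has $V_1(\Mt)\geq1/n!$. Applying this to an oriented cover and rescaling gives $V_r(\Mt)\geq r^n/n!$, which is at least $c_nv_r$ when $r<R_n$.
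\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
\emph{Step 1: the Jacobian at a point.} On $\Omega$, let
\[\eta=\frac{\beta+\Theta_r+E}m.\]
Since $m\geq K$, we have $\eta=o(1)$. Fix $x\in\widetilde\Omega$, and write $V=\Vol B(x,r)$. By~\eqref{eq:standing} we have $V\leq v_r$, so the signed measure that defines $\Theta_r$ has total variation at most $2v_r\Theta_r$. If we define the outer term by
\[\bT=\theta\int_{B(x,r)}(I-u\otimes u)\,dy+\tfrac hn\theta(v_r-V)I,\]
where the ball is taken in $Y_1$, then $\tr\bT=h\theta v_r$ and
\begin{equation}\label{eq:outer}
\abs{\bT-\tfrac hn\theta v_rI}+\theta(v_r-V)+\abs{\theta\int_{B(x,r)}G'u\,dy}\lesssim\Theta_r.
\end{equation}

Define a density $\varpi$ on $Y$ by $\varpi=b+f(t)-f(\hat t)$ on $Y_1$ and $\varpi=b$ on $Y_2$. By~\eqref{eq:hat} we have $\varpi\geq b$. On $Y_1$ we have $a=b+f(t)-\theta\mathbf 1_{t<r}$, so
\begin{equation}\label{eq:difference}
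\varpi-a=\begin{cases}\theta\mathbf 1_{t<r}-f(\hat t)&\text{on }Y_1,\\ b-a&\text{on }Y_2.\end{cases}
\end{equation}
Let $N=\int\varpi\,dy$ and $c_0=\theta v_r-c_f=O(1)$. By~\eqref{eq:inner1}, \eqref{eq:outer}, and~\eqref{eq:difference},
\[N=(m+c_0)(1+O(\eta)).\]
Let $d\pi=\varpi\,dy/N$ and $w=bG'e/\varpi$, so that $\abs w\leq1$. Substituting~\eqref{eq:difference} into the definition of $\bH$ gives $\bH=N(H+\bR)$, where
\begin{align*}
H&=I-\int u\otimes u\,d\pi+Z,\\
NZ&=\int_YaP\,dy-\int_{Y_1}\psi(\hat t)P\,dy+\tfrac hn\theta(v_r-V)I,\\
N\bR&=\bB-\bT-\int_{Y_2}(b-a)(I-u\otimes u)\,dy.
\end{align*}
We have $Z\geq0$, by~\eqref{eq:hat} and because $V\leq v_r$. By~\eqref{eq:inner1} and~\eqref{eq:outer},
\[\abs\bR\lesssim\eta,\qquad\tr\bR=\frac{\tr\bB-h\theta v_r}{m+c_0}+O(\eta^2+E).\]
In particular $H=\bH/m+o(1)$, so $\frac1{10}I\leq H\leq CI$.

Let $\Lambda$ and $U$ be as in Lemma~\ref{lem:algebra}, and let $\gamma=1-\det\Lambda\in[0,2]$. That lemma gives $H=\frac hnI+O(\sqrt\gamma)$ and $\Lambda=U+O(\sqrt\gamma)$. Equation~\eqref{eq:bary} says that $dF=(I+H^{-1}\bR)^{-1}\Lambda$. We conclude that
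\begin{equation}\label{eq:eps}
\varepsilon\lesssim\sqrt\gamma+\eta\quad\text{on }\Omega,\qquad\gamma\gtrsim1\quad\text{on }\bad,
\end{equation}
and, by expanding the determinant, that
\begin{equation}\label{eq:J}
1-J=\gamma+\frac nh\cdot\frac{\tr\bB-h\theta v_r}{m+c_0}+O\bigl(\eta\sqrt\gamma+\eta^2+E\bigr).
\end{equation}

We also need to know that $m$ varies slowly. Lemma~\ref{lem:algebra} gives $\int\abs{bG'Ue-\varpi u}\,dy\lesssim m\sqrt\gamma$, and hence $\int(\varpi-bG')\,dy\lesssim m\sqrt\gamma$. Both $b$ and $\varpi G'$ lie between $bG'$ and $\varpi$. Using the first equation of~\eqref{eq:bary}, we obtain
\[\tfrac1hU\nabla m=\int bUe\,dy=\int\varpi G'u\,dy+O(m\sqrt\gamma)=\int(\varpi-a)G'u\,dy+O(m\sqrt\gamma).\]
By~\eqref{eq:inner1}, \eqref{eq:outer}, and~\eqref{eq:difference}, this gives
\begin{equation}\label{eq:gradm}
\abs{\nabla m}\lesssim m(\sqrt\gamma+\eta)\quad\text{on }\Omega.
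\end{equation}

For the rest of the proof, we measure all errors against the finite quantity
\[\Delta=\delta+\int_\Omega(\gamma+\eta^2+E).\]

\emph{Step 2: the quadratic error.} We claim that
\begin{equation}\label{eq:quadratic}
\int_\Omega(\eta^2+E)=o(\Delta).
\end{equation}
We have $\eta^2\lesssim\beta^2/K^2+E+\Theta_r^2/m^2$. By Lemmas~\ref{lem:balls} and~\ref{lem:inner}, only the last term needs attention.

By~\eqref{eq:inner1} and~\eqref{eq:J}, we have $\abs{1-J}\lesssim\beta/K+\gamma+\eta^2+E$. So by~\eqref{eq:expand} we can write $q-1=Q+q_1+q_2$ on $T^1M_0$, where $\int q_1^2\lesssim\Delta/K^2$ and $\int\abs{q_2}\lesssim\Delta$. Then
\begin{align*}
\min(1,\tau(\xi,L)^2)\lesssim{}&\Bigl(\int_0^LQ(\xi_s)\,ds\Bigr)^2+\Bigl(\int_0^Lq_1(\xi_s)\,ds\Bigr)^2\\
&+\int_0^L\abs{q_2(\xi_s)}\,ds+\min(1,\ell(\xi,L)).
\end{align*}
Lemmas~\ref{lem:segments}, \ref{lem:variance}, and~\ref{lem:balls}(1) now give
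\[\int_\Omega\Theta_L^2\lesssim\bigl(L^{3/2}+L^2/K^2\bigr)\Delta\qquad\text{for }1\leq L\leq r.\]
On $\Omega$ we have $m\gtrsim m_*$, by~\eqref{eq:mass} and $m\geq K$. So Lemma~\ref{lem:balls}(2) gives the same upper bound for $\Vol(\Omega\cap\{m\leq L\})$ when $K\leq L\leq cr$. Summing over the values $L=2^iK$ in this range, we obtain
\begin{align*}
\int_\Omega\frac{\Theta_r^2}{m^2}&\lesssim\frac1{r^2}\int_\Omega\Theta_r^2+\sum_L\frac{\Vol(\Omega\cap\{m\leq L\})}{L^2}\\
&\lesssim\Bigl(\frac1{\sqrt K}+\frac{\log r}{K^2}\Bigr)\Delta.
\end{align*}
This proves~\eqref{eq:quadratic}.

\emph{Step 3: the linear term.} Combining~\eqref{eq:inner2}, \eqref{eq:J}, and~\eqref{eq:quadratic}, on $\Omega$ we have
\begin{equation}\label{eq:Jlower}
1-J\geq\frac\gamma2+\frac nh\cdot\frac{\mathbf 1_W\cdot(\mathcal L\circ F)}{m+c_0}-\mathrm{err},\qquad\int_\Omega\abs{\mathrm{err}}=o(\Delta).
\end{equation}
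The term $\mathcal L$ is of first order in $\varepsilon$, so it must be cancelled rather than estimated. Define the $O(1)$ constants
\[c_2=\Vol(\mathbb S^{n-1})\int_0^\infty\Bigl(\alpha_1+\frac{\alpha_2}n\Bigr)ds,\qquad c_1=c_0-\frac nhc_2,\]
and let $\phi=1/(m+c_1)$ on $\Omega$. We claim that
\begin{equation}\label{eq:linear}
\int_W\phi\cdot(\mathcal L\circ F)=c_2\int_\Omega\phi\,(1-J)+O(\Delta/K).
\end{equation}

Let $\phi_0=\phi\circ F^{-1}$ on $W_0$, extended by zero to $M_0$. We have $\phi\lesssim1/K$, and~\eqref{eq:gradm} gives $\abs{\nabla\phi}\lesssim(\sqrt\gamma+\eta)/K\lesssim1/K$. Suppose that both endpoints of $[\xi,s]$ lie over $W_0$. Integrating $\nabla\phi$ along the arc from Lemma~\ref{lem:segments} when $\ell<1$, and using the bound on $\phi$ otherwise, gives
\[K^2\abs{\phi_0(\xi_s)-\phi_0(\xi)}^2\lesssim s\int_0^s(\gamma+\eta^2)(\xi_{s'})\,ds'+\min(1,\ell(\xi,s)).\]
Here $\gamma+\eta^2$ is transferred to $M_0$ in the same way as $\phi$. The remaining vectors $\xi$ have measure $O(\delta)$, so
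\[\int_{T^1M_0}\abs{\phi_0(\xi_s)-\phi_0(\xi)}^2d\xi\lesssim(1+s)^2\Delta/K^2.\]

The left side of~\eqref{eq:linear} equals $\int_{M_0}\phi_0\mathcal Lj$. The functions $\mathcal L$, $j-1$, and $q-1$ have squared $L^2$ norms $O(\delta)$. So by the Cauchy--Schwarz inequality, at a cost of $O(\Delta/K)$ we may drop the factor $j$ and then replace $\phi_0(\xi)$ by $\phi_0(\xi_s)$ inside the integral that defines $\mathcal L$. By the invariance of $d\xi$, the result is
\[\int_0^\infty\int_{T^1M_0}\phi_0\cdot\bigl(\alpha_1(s)(j-1)+\alpha_2(s)(q-1)\bigr)\,d\xi\,ds.\]
Since $Q$ has average zero on each unit tangent sphere, \eqref{eq:expand} shows that this is $c_2\int_{M_0}\phi_0\lambda+O(\delta/K)$. Finally,
\[\int_{M_0}\phi_0\lambda=\int_W\phi\,(1-J)J=\int_\Omega\phi\,(1-J)+O(\delta/K).\]
This proves~\eqref{eq:linear}.

Now multiply~\eqref{eq:Jlower} by $(m+c_0)\phi=1+\frac nhc_2\phi$, which lies between $\frac12$ and $2$, and integrate over $\Omega$. By~\eqref{eq:linear}, the term $\frac nhc_2\int_\Omega\phi\,(1-J)$ appears on both sides. Cancelling it leaves
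\begin{equation}\label{eq:integrated}
\int_\Omega(1-J)\geq\frac14\int_\Omega\gamma-o(\Delta).
\end{equation}

\emph{Step 4: conclusion.} By Lemma~\ref{lem:balls}(3) and~\eqref{eq:eps}, we have $\Vol\thin+\Vol\bad\lesssim\Delta$. Since $\int_{M_0}\deg_\Omega=\int_\Omega J$, inequality~\eqref{eq:degree} gives
\[\Vol M_0-\int_\Omega J\leq(1-c)\Vol(M\setminus\Omega)+o(\Delta).\]
Combining this with~\eqref{eq:integrated}, we obtain
\begin{equation}\label{eq:final}
(\Vol M_0-\Vol M)+c\Vol(M\setminus\Omega)+\frac14\int_\Omega\gamma\leq o(\Delta).
\end{equation}
All three terms on the left are nonnegative, so each is $o(\Delta)$.

By~\eqref{eq:eps} and~\eqref{eq:quadratic}, the quantities $\int_\Omega\varepsilon^2$ and $\Vol\bad$ are then $o(\Delta)$. By~\eqref{eq:perimeter} and~\eqref{eq:degree}, so are $\Area\partial\Omega$ and $\int\abs{1-\deg_\Omega}$. We have now bounded every term of $\Delta$ other than $\zeta'$, so
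\[\Delta\leq\zeta'+o(\Delta).\]
When $r$ is large in terms of $n$, this gives $\Delta\leq2\zeta'$. Together with~\eqref{eq:final}, it proves the theorem.
\end{proof}

\section{Open questions}\label{sec:open}

What remains of Conjecture~\ref{conj:guth} is the range $0<r<R_n$ for $n\geq3$. Our proof depends on the mass $m$ being large, and we have not computed the value of $R_n$ that it gives. As $r\to0$, the conjecture implies Schoen's conjecture that a metric on $M$ with scalar curvature at least $-n(n-1)$ has at least the hyperbolic volume; see~\cite{guth11}. A question that avoids this limit is the following.

\begin{question}
Does Theorem~\ref{thm:main} hold with $R_n=1$?
\end{question}

The entropy theorem of~\cite{besson95} also applies to the other locally symmetric spaces of negative curvature, so one can ask for the same refinement there.

\begin{question}
Does Theorem~\ref{thm:main} hold when $\Hn$ is replaced by a complex, quaternionic, or Cayley hyperbolic space?
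\end{question}

One obstacle is Lemma~\ref{lem:variance}, whose proof uses the exact form of the Hessian of the distance function in constant curvature.

\end{document}
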